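\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\G{\Gamma}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\Ha{\mathcal H}
\newcommand\ip[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Waists in rank one]{Waist inequalities and cosystolic expansion for quaternionic and octonionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove linear waist inequalities in codimension up to four for closed octonionic hyperbolic manifolds and for closed quaternionic hyperbolic manifolds of real dimension at least $36$. Every continuous map from such a manifold $M$ to $\R^4$ has a fiber of volume at least $c\vol(M)$. The constant depends only on the universal cover and a lower bound for the injectivity radius, so it is uniform over finite covers. Earlier results for these manifolds stop at codimension two.

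We also show that small cocycles of degree at most three, with arbitrary coefficients, have small primitives. In the quaternionic case this range of degrees is optimal.

The proofs move chains off small sets by pushing them out to large spheres. The cost of doing so is offset by a spectral gap, which in the quaternionic case comes from a non-linear Bochner formula.
\end{abstract}

\maketitle

\section{Introduction}

A family of closed Riemannian $d$-manifolds satisfies a {\em linear waist inequality in codimension $m$} if every map from a member $M$ of the family to $\R^m$ has a fiber of $(d-m)$-volume at least $c\vol(M)$, with $c>0$ independent of $M$. For $m=1$ this is the Riemannian form of being an expander, and property $(T)$ supplies many examples. Gromov \cite{Gr2} asked for natural families of bounded geometry, either manifolds or complexes, with this property for $m\geq2$. Such complexes were obtained from Bruhat--Tits buildings by Kaufman--Kazhdan--Lubotzky and Evra--Kaufman \cite{KKL,EK}, and locally symmetric spaces are the corresponding candidates among manifolds.

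Fr\c{a}czyk and Lowe \cite{FL1,FL2} proved the inequality in codimension two for closed octonionic hyperbolic manifolds, and in codimension up to a fixed fraction of the rank for split simple groups. Their method compares the growth of a minimal submanifold with the decay of matrix coefficients. Bader and Sauer \cite{BS1} proved it in codimension two for the finite covers of any closed manifold whose fundamental group has property $(T)$. In \cite{BS2} they raise the question of extending this to higher codimension, in connection with higher property $(T)$, that is, with vanishing of unitary cohomology in higher degrees. For octonionic manifolds this vanishing holds through degree three, so the analogue of their theorem is an inequality in codimension four. To our knowledge no case of codimension greater than two was known in rank one.

Here we prove the octonionic inequality in codimension four. We also prove it for quaternionic manifolds of large dimension, although their unitary cohomology can be non-zero already in degree two. The comparison between a growth rate and a decay rate is an idea from \cite{FL1}. We apply it to chains of low dimension, which we are free to choose, in place of minimal submanifolds of low codimension. Two further ingredients are needed: a spectral gap for small sets which exceeds the gap given by representation theory, and an iteration which uses an $L^2$ estimate on forms to gain one more degree.

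The waist inequalities are stated in subsection \ref{ss:waist}. They follow from the results on cochains in subsection \ref{ss:cofill}, which are also applied to systoles in subsection \ref{ss:systole}. Everything rests on the theorem in subsection \ref{ss:push}. Section \ref{s:proofs} contains the proofs.

Throughout, $X$ is either the octonionic hyperbolic plane $\mathbf H^2_{\mathbb O}$ or the quaternionic hyperbolic space $\mathbf H^n_{\mathbb H}$ with $n\geq4$, with curvature normalized to lie in $[-4,-1]$. We write $d=\dim X$ and $X=G/K$, where $G$ is the isometry group, which is connected, and $K$ is the stabilizer of a point $o$. Put
$$k=\begin{cases}3&\text{if }X=\mathbf H^2_{\mathbb O},\text{ or }X=\mathbf H^n_{\mathbb H}\text{ with }n\geq9,\\
2&\text{if }X=\mathbf H^n_{\mathbb H}\text{ with }4\leq n\leq8.\end{cases}$$
We let $M=\G\backslash X$ be a closed manifold of injectivity radius at least $\rho$. We let $T$ be a triangulation of $M$ which is $L$-bi-Lipschitz to $M$ when its simplices are given the standard metric. Such a triangulation exists with $L$ depending only on $X$ and $\rho$ \cite[Theorem 1.14]{At}. For the covers of a fixed manifold one can simply lift a triangulation. Unless stated otherwise, the positive constants $c,C,\varepsilon$ depend only on $X$, $\rho$ and $L$.

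\subsection{Waist results}\label{ss:waist}

We write $\Ha^s$ for Hausdorff measure.

\begin{theorem}\label{t:waist}
Let $1\leq m\leq k+1$ and let $f:M\to\R^m$ be continuous. Then
\begin{enumerate}
\item some fiber of $f$ has $\Ha^{d-m}$-measure at least $c\vol(M)$, and
\item some fiber of $f$ meets at least $c\vol(M)$ of the $m$-simplices of $T$.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item The second conclusion says that the $(k+1)$-skeleta of the complexes $T$ are bounded degree topological expanders.
\item The maps in \cite{FL2} are generic and piecewise linear, and those in \cite{BS1} are real analytic. Here continuity suffices.
\item The codimension two theorem of \cite{FL2} needs no bound on the injectivity radius. We do not remove that bound here, and we do not know whether the range of $m$ is optimal.
\end{enumerate}

\subsection{Cofilling results}\label{ss:cofill}

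For a simplicial cochain $\alpha$ on $T$, let $\#\alpha$ be the number of simplices on which it is non-zero.

\begin{theorem}\label{t:small}
Let $A$ be an abelian group and $1\leq j\leq k$. Every cocycle $\alpha\in C^j(T;A)$ with $\#\alpha\leq\varepsilon\vol(M)$ is of the form $\delta\beta$ with $\#\beta\leq C\#\alpha$. The constants do not depend on $A$.
\end{theorem}

Every cochain satisfies $\#\beta\leq C\vol(M)$, so it follows that all coboundaries in these degrees have primitives of proportional size. This property, together with the absence of small non-trivial cocycles, is called {\em cosystolic expansion}. For octonionic manifolds and $j\leq2$, results of this kind are proved in \cite{FL1}, including a non-abelian version that we do not treat. With real coefficients the statement about coboundaries holds in one more degree.

\begin{theorem}\label{t:real}
Every coboundary $\alpha\in C^{k+1}(T;\R)$ is of the form $\delta\beta$ with $\#\beta\leq C\#\alpha$.
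\end{theorem}

The gain of one degree parallels the one found in \cite{BS1}, which is obtained there from a fixed point theorem for $L^1$ and total unimodularity. Our argument for it is different.

\subsection{An application to systoles}\label{ss:systole}

\begin{theorem}\label{t:systole}
Let $1\leq j\leq k$ and let $A$ be an abelian group. If a compact set $F\subset M$ carries a non-zero class of $H_{d-j}(M;A)$, then $\Ha^{d-j}(F)\geq c\vol(M)$.
\end{theorem}

For quaternionic manifolds, Theorem \ref{t:systole} is false with $j=4$, and hence so is Theorem \ref{t:small}. Indeed, an arithmetic manifold defined by a Hermitian form contains an immersed closed totally geodesic quotient of $\mathbf H^{n-1}_{\mathbb H}$. Its fundamental group is separable \cite{Be}, so it lifts to covers of arbitrarily large degree. Each lift is non-zero in real homology, since the $(n-1)$-st power of the parallel $4$-form restricts to a volume form on it. Thus for $n\geq9$ the range of degrees in both theorems is optimal.

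\subsection{Moving chains off small sets}\label{ss:push}

Let $\tilde T$ be the lift of $T$ to $X$. All chain maps are assumed to preserve the augmentation.

\begin{defn}
A linear map between groups of chains in $X$ has {\em displacement} at most $R$ if the image of each simplex is supported within distance $R$ of that simplex. Its {\em norm} is the supremum of the $\ell^1$ norms of these images.
\end{defn}

If $z=\sum z_\tau\tau$ is a $j$-chain of $T$ or $\tilde T$, and $u\geq0$ is a function on the $j$-simplices of $T$, we write $u[z]=\sum|z_\tau|u(\tau)$. A $\G$-equivariant chain map of $\tilde T$ descends to $T$, and we use the same letter for both.

\begin{theorem}\label{t:push}
Let $1\leq j\leq k$ and $\theta>0$. There are $\varepsilon_\theta,R_\theta>0$ with the following property. For every function $u\geq0$ on the $j$-simplices of $T$ with $\|u\|_2^2\leq\varepsilon_\theta\vol(M)$, there is an equivariant chain map $\Phi$ of $C_*(\tilde T;\mathbb Z)$, defined in degrees at most $j$ and of displacement at most $R_\theta$, such that
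$$u[\Phi\sigma]<1$$
for all but at most $\theta\|u\|_2^2$ of the $j$-simplices $\sigma$ of $T$.
\end{theorem}

When $u$ is the characteristic function of a set $S$, the conclusion is that $\Phi\sigma$ avoids $S$ with at most $\theta|S|$ exceptions.

\section{Proofs}\label{s:proofs}

The first subsection collects some elementary tools. The next two reduce all the other theorems to Theorem \ref{t:push}. In the fourth we deduce that theorem from a spectral estimate, which is proved in the last.

We write $B(E,s)$ for the $s$-neighborhood of $E$. The complex $T$ has bounded degree, and its number of simplices in each dimension is comparable to $\vol(M)$. Balls of bounded radius in $X$ project to $M$ with bounded multiplicity. Functions on $M$ are identified with their lifts to $X$.

\subsection{Chains and random simplices}\label{ss:tools}

A {\em coarse $j$-chain} in a metric space is a finite integral combination of tuples $(y_0,\dots,y_j)$, with the usual boundary. Its {\em mesh} is the largest diameter of a tuple in it. A $0$-cycle is required to have coefficient sum zero. After ordering vertices, simplicial chains are coarse chains.

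\begin{lemma}\label{l:carrier}
\begin{enumerate}
\item For each $s$ there is an equivariant Borel chain map $P$ from coarse chains in $X$ of mesh at most $s$ and degree at most $k$ to $C_*(\tilde T;\mathbb Z)$, with displacement and norm bounded in terms of $s$.
\item Let $\Phi$ be an equivariant chain map of $C_*(\tilde T)$, over $\mathbb Z$ or $\R$, defined in degrees at most $j$. Then $1-\Phi=\partial H+H\partial$ in these degrees, for an equivariant $H$. The displacement of $H$ is bounded in terms of that of $\Phi$, and its norm in terms of the displacement and norm of $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Balls in $X$ are contractible, so a simplicial cycle supported in a ball bounds in the subcomplex generated by the simplices meeting that ball. For a given radius these subcomplexes have finitely many combinatorial types. The filling can therefore be chosen with $\ell^1$ norm at most a constant times that of the cycle. Both maps are now built by induction on degree, on representatives of the $\G$-orbits. For $P$ one first replaces each point by a nearest vertex, in an equivariant Borel way.
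\end{proof}

The next lemma is Markov's inequality combined with the Lov\'asz local lemma \cite{EL}. The latter says that finitely many events can all be avoided if each has probability at most $1/(4D)$ and is mutually independent of all but $D$ of the others.

\begin{lemma}\label{l:LLL}
Let $Y_i\geq0$ be finitely many integrable random variables, each a function of a subfamily of one independent family. If each subfamily meets at most $D\geq1$ of the others, then there is an outcome with $Y_i\leq4D\,\E Y_i$ for all $i$.
\end{lemma}

Normalize Haar measure on $G$ so that it projects to volume on $X$. Suppose that a random tuple $(g_0,\dots,g_j)\in G^{j+1}$ has bounded density, and that the points $g_io$ lie within bounded distance of $x\in X$. Substituting $h_i=g_0^{-1}g_i$ gives, for Borel $F\geq0$,
\begin{equation}\label{e:average}
\E F(g_0,\dots,g_j)\leq C\sup_h\int_{\{g\,:\,go\in B(x,C)\}}F(g,gh_1,\dots,gh_j)\,dg,
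\end{equation}
where $h$ runs over the possible values of $(h_1,\dots,h_j)$.

The {\em straight simplex} on an ordered tuple in $X$ is defined by iterated geodesic coning. It is $G$-equivariant, compatible with faces, and uniformly Lipschitz for tuples of bounded diameter. By a {\em random straight simplex} we mean one whose vertices are independent and uniformly distributed in unit balls at bounded distance from each other. The $t$-neighborhood of a straight $m$-simplex of bounded diameter has volume at most $Ct^{d-m}$ for $t\leq1$. So by \eqref{e:average}, a random straight $m$-simplex satisfies
\begin{equation}\label{e:hit}
\mathbb P(\text{it meets a given ball of radius }t\leq1)\leq Ct^{d-m}.
\end{equation}
Moving the vertices of $T$ independently in unit balls and straightening gives a random map $\Psi_0:M\to M$ homotopic to the identity. Here and below, such constructions are made equivariantly in $X$.

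\subsection{Reduction of waists and systoles to cofilling}

\begin{proof}[Proof of Theorem \ref{t:systole}]
Suppose $\Ha^{d-j}(F)<W$. Cover $F$ by balls of radii $t_i\leq1$ with $\sum t_i^{d-j}\leq CW$. Each ball can be reached by boundedly many simplices. By \eqref{e:hit} we may thus choose $\Psi_0$ so that at most $CW$ of the $j$-simplices have image meeting $F$. The Poincar\'e dual of a class carried by $F$ vanishes on $M\setminus F$. Its pullback by $\Psi_0$ therefore vanishes on the subcomplex of simplices whose image misses $F$, and is represented by a cocycle $\alpha$ with $\#\alpha\leq CW$. If $CW\leq\varepsilon\vol(M)$, the class is zero by Theorem \ref{t:small}.
\end{proof}

For waists we use Gromov's filling argument \cite{Gr1,Gr2}; see also \cite{DKW,BS1}. We allow the triangulation of $M$ to move with the point of the target. Let $\Sigma$ be a rescaled standard periodic triangulation of $\R^m$, and let $\Psi:M\times\R^m\to M$ be continuous. For a simplex $\tau$ of $\Sigma$, let $n(\tau)$ be the number of simplices $\sigma$ of $T$ such that $\dim\sigma+\dim\tau=m$ and $\Psi(\sigma\times\tau)$ meets $f^{-1}(\tau)$.

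\begin{lemma}\label{l:filling}
If $1\leq m\leq k+1$, then $\max_\tau n(\tau)\geq c\vol(M)$.
\end{lemma}

\begin{proof}
Consider the map $\phi(x,y)=y-f(\Psi(x,y))$ on the cell complex $T\times\Sigma$. The closed cells on which $\phi$ has no zero form a subcomplex. Pull back the standard generator of $H^m(\R^m,\R^m\setminus0;\R)$, and represent the result by a cellular cocycle $\alpha$ vanishing on this subcomplex. Define $\alpha_\tau\in C^{m-\dim\tau}(T;\R)$ by $\alpha_\tau(\sigma)=\pm\alpha(\sigma\times\tau)$, and extend linearly in $\tau$. With suitable signs, depending only on $\dim\tau$, we have
$$\delta\alpha_\tau=\alpha_{\partial\tau},\qquad\#\alpha_\tau\leq n(\tau).$$
If $D$ is a large cube, viewed as an $m$-chain of $\Sigma$, then $\alpha_D(v)=\pm1$ for every vertex $v$ of $T$. Indeed, up to sign this number is the degree of $\phi(v,\cdot)$, which is at bounded distance from the identity.

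Suppose that $W=\max n(\tau)$ is at most a sufficiently small multiple of $\vol(M)$. For $\dim\tau<m$ we construct cochains $\beta_\tau$ with
$$\delta\beta_\tau=\alpha_\tau-\beta_{\partial\tau},\qquad\#\beta_\tau\leq CW,$$
taking $\beta_\tau=0$ when $\tau$ misses $f(M)$. The cocycles attached to the vertices of $\Sigma$ are all cohomologous, and they vanish far away. So they are coboundaries, and Theorem \ref{t:real} or Theorem \ref{t:small} provides $\beta_\tau$ for vertices $\tau$. For $\dim\tau\geq1$, induction shows that $\alpha_\tau-\beta_{\partial\tau}$ is a cocycle of degree at most $k$, supported on at most $CW$ simplices. If $\dim\tau<m$, Theorem \ref{t:small} provides $\beta_\tau$. If $\dim\tau=m$, this cocycle is a constant function which vanishes somewhere, so it is zero. Summing over $D$ gives $\alpha_D=\beta_{\partial D}=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:waist}]
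For (2), take $\Psi(x,y)=x$. Each $y$ has a neighborhood whose preimage meets only simplices that meet $f^{-1}(y)$. If $\Sigma$ is fine enough, each $\tau$ meeting $f(M)$ lies in such a neighborhood. Every simplex of $T$ of dimension at most $m$ is a face of an $m$-simplex, so Lemma \ref{l:filling} gives the claim.

For (1), suppose that all fibers have measure less than $W$. Each fiber is covered by open balls of radii $t_i\leq1$ with $\sum t_i^{d-m}\leq CW$, and these balls also cover all nearby fibers. If $\Sigma$ is fine enough, each $f^{-1}(\tau)$ therefore has such a cover. Order the vertices of $T$ and of $\Sigma$, and triangulate $T\times\Sigma$ in the usual way, with no new vertices. Send each vertex $(v,w)$ to an independent uniform point in the unit ball about $v$, and extend by straight simplices to a map $\Psi$. By \eqref{e:hit}, $\E\,n(\tau)\leq CW$.

The variable $n(\tau)$ depends only on the choices at pairs $(v,w)$ with $w\in\tau$. The degree of $\Sigma$ does not depend on its scale, and only finitely many $\tau$ meet $f(M)$. By Lemma \ref{l:LLL} we can arrange that $n(\tau)\leq CW$ for all $\tau$. Now Lemma \ref{l:filling} gives $W\geq c\vol(M)$.
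\end{proof}

\subsection{Reduction of cofilling to moving chains}

\begin{proof}[Proof of Theorem \ref{t:small}]
Apply Theorem \ref{t:push} with $\theta=1/2$ to the characteristic function of the support of $\alpha$, and take $H$ from Lemma \ref{l:carrier}. Then
$$\alpha-\alpha\Phi=\delta(\alpha H),\qquad\#(\alpha\Phi)\leq\tfrac12\#\alpha,\qquad\#(\alpha H)\leq C\#\alpha.$$
Repeat with the cocycle $\alpha\Phi$ until zero is reached, and add the primitives.
\end{proof}

Theorem \ref{t:real} needs in addition an $\ell^2$ estimate. It is a standard consequence of vanishing of unitary cohomology and the comparison of forms with cochains \cite{Do}. We include a proof because we need uniformity in $M$.

\begin{lemma}\label{l:l2}
For every $b\in C^k(T;\R)$ there is a cocycle $z$ with $\|b-z\|_2\leq C\|\delta b\|_2$.
\end{lemma}

\begin{proof}
By the Vogan--Zuckerman classification \cite{VZ}, $H^3(\mathfrak g,K;\pi)=0$ for every irreducible unitary representation $\pi$ of $G$. In the octonionic case there is no such cohomology in degrees $1,2,3$. In the quaternionic case, the weights of $\mathfrak p=T_oX$ at the element $(x_0,\dots,x_n)$ defining a cohomological representation are $\pm x_0\pm x_i$ for $1\leq i\leq n$. The cohomology is that of the compact dual symmetric space of the Levi factor, shifted by the number of positive weights. If $x_0=0$, the shift is even and the compact dual is a quaternionic projective space. If $x_0\neq0$, the shift is at least $n\geq4$.

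It follows that the Hodge Laplacian on $3$-forms of closed quotients of $X$ has a uniform positive lower bound. Otherwise take unit eigenforms $\omega_i\in\Hom_K(\Lambda^3\mathfrak p,L^2(\G_i\backslash G))$ with eigenvalues tending to $0$. By Kuga's lemma they are Casimir eigenvectors with eigenvalues tending to $0$. Their $K$-types are fixed, so all derivatives of their matrix coefficients are uniformly bounded. A limit of these matrix valued positive definite functions defines a unitary representation $\pi$ and a non-zero element of $\Hom_K(\Lambda^3\mathfrak p,\pi)$ killed by the Casimir operator. After disintegrating we may take $\pi$ irreducible. Then $H^3(\mathfrak g,K;\pi)\neq0$ by \cite[II.3.1]{BW}, a contradiction. As $k$ is $2$ or $3$, every exact $L^2$ form $\omega$ of degree $k+1$ on $M$ is therefore $d\eta$ with $\|\eta\|_2\leq C\|\omega\|_2$.

Let $\mathcal W$ be the Whitney map from cochains to forms. It commutes with the differentials and is bounded from $\ell^2$ to $L^2$. In the other direction, put $\mathcal I\omega(\sigma)=\E\int_{\Psi_0(\sigma)}\omega$. By \eqref{e:average}, $|\mathcal I\omega(\sigma)|\leq C\int_{B(\sigma,C)}|\omega|$. So $\mathcal I$ is bounded from $L^2$ to $\ell^2$, and it commutes with the differentials by Stokes' theorem and density. The composition $\mathcal{IW}$ is dual to a chain map of bounded displacement and norm. Lemma \ref{l:carrier} gives $1-\mathcal{IW}=\delta h+h\delta$ with $h$ bounded on $\ell^2$. Choose $\eta$ as above for $\omega=\mathcal W\delta b$. Then $z=b-\mathcal I\eta-h\delta b$ is the required cocycle.
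\end{proof}

\begin{proof}[Proof of Theorem \ref{t:real}]
We may assume that $\#\alpha/\vol(M)$ is less than a small constant, since otherwise any primitive will do. Let $\beta$ be a primitive of $\alpha$, let $t>0$, and let $S$ be the set of simplices on which $|\beta|>t$. We show how to halve $t$ while keeping $S$ small.

Let $b$ equal $\beta$ off $S$ and $0$ on $S$. Then $|\delta b|\leq(k+2)t$, and $\delta b=\alpha$ on simplices with no face in $S$. By Lemma \ref{l:l2} there is a cocycle $z$ with $\|b-z\|_2^2\leq Ct^2(\#\alpha+|S|)$. Hence the function
$$u=1_S+\frac2t\,|b-z|$$
satisfies $\|u\|_2^2\leq C_1(\#\alpha+|S|)$. Fix $\theta=1/(2C_1)$. Provided $C_1(\#\alpha+|S|)\leq\varepsilon_\theta\vol(M)$, Theorem \ref{t:push} and Lemma \ref{l:carrier} give maps $\Phi$ and $H$. The cochain
$$\beta'=(\beta-z)-\delta\bigl((\beta-z)H\bigr)=(\beta-z)\Phi+\alpha H$$
is again a primitive of $\alpha$. If $u[\Phi\sigma]<1$, then the integral chain $\Phi\sigma$ avoids $S$, and so
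$$|(\beta-z)(\Phi\sigma)|=|(b-z)(\Phi\sigma)|<t/2.$$
Also $\#(\alpha H)\leq C_2\#\alpha$. The set $S'$ on which $|\beta'|>t/2$ thus satisfies
$$|S'|\leq\tfrac12(\#\alpha+|S|)+C_2\#\alpha.$$
With $C_3=1+2C_2$, the bound $|S|\leq C_3\#\alpha$ is preserved. This bound also guarantees the proviso above, since $\#\alpha/\vol(M)$ is small.

Start with any primitive and with $t$ so large that $S$ is empty, and iterate. Some set $S$ with $|S|\leq C_3\#\alpha$ occurs infinitely often. The restrictions of the primitives of $\alpha$ to the complement of $S$ form a finite dimensional affine space, and $0$ lies in its closure. Hence $\alpha$ has a primitive supported on $S$.
\end{proof}

\subsection{Chains near large spheres}

We now prove Theorem \ref{t:push}. Put $w_0=0$ and, for $1\leq j\leq k$,
$$w_j=j\quad\text{(quaternionic case)},\qquad w_j=2j-1\quad\text{(octonionic case)}.$$
We will replace each $j$-simplex by a random chain of size $Ce^{w_jr}$ at distance about $r$ from it. This growth has to be offset by decay of the operator $A_r$ which averages a function over spheres of radius $r$ in $X$. The following estimate is proved in the next subsection.

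\begin{theorem}\label{t:decay}
There are $\mu>w_k$ and $C$ such that for each $r\geq0$ there is $\varepsilon(r)>0$ with the following property. If $h\in L^2(M)$ is supported in a union of at most $\varepsilon(r)\vol(M)$ unit balls, then
$$\|A_rh\|_2\leq Ce^{-\mu r}\|h\|_2.$$
\end{theorem}

In this subsection the constants $c$ and $C$ never depend on $r$.

Let $a_t$ be the transvections along a unit speed geodesic through $o$, and let $Z$ be their centralizer in $K$. Let $N$ be the unipotent radical of the stabilizer of the backward endpoint, and let $P_+$ be the stabilizer of the forward endpoint. Then $N$ is a quaternionic or octonionic Heisenberg group, with Lie algebra $\mathfrak n_1\oplus\mathfrak n_2$. Its dilations $D_t\exp(v_1+v_2)=\exp(tv_1+t^2v_2)$ satisfy $a_{-r}xa_r=D_{e^r}x$. Give $N$ a left invariant Riemannian metric with $\mathfrak n_1\perp\mathfrak n_2$, and put
$$N(R)=\{\exp(v_1+v_2):|v_1|\leq R,\ |v_2|\leq R^2\}.$$
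For $R\geq1$, the set $N(R)$ has diameter at most $CR$, and the ball of radius $R$ about the identity lies in $N(CR)$.

We use a theorem of Gruber \cite[Theorem 3 and \S5.1]{Gru}, which builds on Young's work \cite{Yo} and on Gromov's $h$-principle. In the quaternionic Heisenberg group with $\mathfrak n_1=\mathbb H^{n-1}$, for $2\leq j\leq n-1$, every integral Lipschitz $(j-1)$-cycle of mass at most $l$, where $l\geq1$, bounds a chain of mass at most $Cl^{j/(j-1)}$. The isotropic regular subspace required by that theorem is $\R^{n-1}\subset\mathbb H^{n-1}$. Note that $k\leq n-1$.

\begin{lemma}\label{l:nil}
Let $1\leq j\leq k$. For each $C$ there is $C'$ such that the following holds for all $R\geq1$. Every coarse $(j-1)$-cycle in $N(CR)$, of mesh at most $C$ and $\ell^1$ norm at most $CR^{w_{j-1}}$, bounds a coarse chain in $N(C'R)$ of mesh at most $C'$ and $\ell^1$ norm at most $C'R^{w_j}$.
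\end{lemma}

\begin{proof}
For $j=1$, join the points by subdivided geodesics. Let $j\geq2$, and fix a smooth triangulation of $N$ invariant under a cocompact lattice. The construction of Lemma \ref{l:carrier}(1) applies to $N$. By coning, the resulting chain map is homotopic to the identity of the coarse chains, through a homotopy of bounded displacement and norm. So we may assume that the given cycle $z$ is simplicial. By the Federer--Fleming theorem \cite[Theorem 10.3.3]{Ep}, a Lipschitz filling of $z$ can be replaced by a nearby simplicial filling of comparable mass.

In the octonionic case, fill $z$ by the homotopy $D_t$, $0\leq t\leq1$. These maps are $1$-Lipschitz, and points of $N(CR)$ move with speed $O(R^2)$. The mass of the filling is $O(R^{w_{j-1}+2})=O(R^{w_j})$.

In the quaternionic case, let $b$ be a simplicial filling of least $\ell^1$ norm. By Gruber's theorem, $\|b\|_1=O(R^j)$. Its support is controlled by the usual argument for minimal fillings. Let $b_t$ be the part of $b$ on simplices at distance at least $t$ from the support of $z$, and let $V(t)=\|b_t\|_1$. If $s$ exceeds the diameter of every simplex, then $\|\partial b_t\|_1\leq(j+1)(V(t-s)-V(t))$ for $t\geq s$. The chain $b_t$ is a least filling of its own boundary, so Gruber's theorem gives
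$$V(t-s)\geq V(t)+cV(t)^{1-1/j}.$$
As long as the integer $V(t)$ is non-zero, $V^{1/j}$ thus drops by a definite amount from $t-s$ to $t$. Hence $V(t)=0$ for some $t=O(R)$.
\end{proof}

For a neighborhood $O$ of $Z$ in $G$, call a tuple $(g_0,\dots,g_j)$ {\em $O$-close} if all the elements $g_i^{-1}g_l$ lie in $O$.

\begin{lemma}\label{l:sphere}
There are $O$ and $C$ such that, for every $r\geq0$, one can assign to the $O$-close tuples with $j\leq k$ coarse $j$-chains $b_r(g_0,\dots,g_j)$ in $X$, in a $G$-equivariant Borel way, so that
\begin{enumerate}
\item $b_r(g_0)=(g_0a_ro)$ and $\partial b_r(g_0,\dots,g_j)=\sum_i(-1)^ib_r(g_0,\dots,\hat g_i,\dots,g_j)$;
\item $b_r(g_0,\dots,g_j)$ has mesh at most $C$ and $\ell^1$ norm at most $Ce^{w_jr}$;
\item its vertices lie at distance between $r-C$ and $r+C$ from $g_0o$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $j$, shrinking $O$ at each step. In place of (3) we prove that the vertices lie within bounded distance of $g_0U_ja_ro$, for a compact set $U_j\subset N$ independent of $r$. This implies (3), because $d(o,xa_ro)=d(x^{-1}o,a_ro)$ differs from $r$ by a bounded amount for $x\in U_j$.

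By equivariance it suffices to treat $g_0=1$. Let $z$ be the cycle which (1) prescribes as the boundary. Multiplication identifies $N\times P_+$ with an open subset of $G$. This subset contains $ZU_{j-1}$, as $Z$ normalizes $N$ and lies in $P_+$. After shrinking $O$ we therefore have $OU_{j-1}\subset U'P'$, with $U'\subset N$ and $P'\subset P_+$ compact. Elements of $P'$ move the points $a_ro$, $r\geq0$, by a bounded amount. So the vertices of $z$, including those of the face $b_r(g_1,\dots,g_j)$, lie within bounded distance of $U'a_ro$.

Define $\iota_r:N\to X$ by $\iota_r(x)=a_rxo$, so that $U'a_ro=\iota_r(D_{e^r}U')$. Two points of $N$ are at bounded distance if and only if their images are, with bounds independent of $r$. Fix a countable net in $N$. For $y\in X$, let $\nu(y)$ be a point of the net whose image is nearest to $y$, chosen in a Borel way. Then $\nu_*z$ satisfies the hypothesis of Lemma \ref{l:nil} with $R=e^r$. It takes only countably many values, and for each of them we fix a filling as in that lemma. Define $b_r(1,g_1,\dots,g_j)$ as the image of this filling under $\iota_r$, plus the prism with boundary $z-(\iota_r\nu)_*z$.
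\end{proof}

\begin{proof}[Proof of Theorem \ref{t:push}]
The unit tangent bundle of $X$ is $G/Z$. Choose a uniformly Lipschitz unit vector field over the $j$-skeleton of $T$. This can be done one dimension at a time. Indeed, a Lipschitz image in $S^{d-1}$ of the boundary of a simplex of dimension at most $3$ misses a ball of definite size, and so the map extends with controlled Lipschitz constant.

Let $T'$ be an iterated barycentric subdivision of the $j$-skeleton. At each vertex $x$ of its lift to $X$, choose $\hat g_x\in G$ representing the vector field, equivariantly under $\G$. Put $g_x=\hat g_xe_x$, where $e_x$ is uniformly distributed in a small identity neighborhood, depends only on the $\G$-orbit of $x$, and is independent for different orbits. We can fix the number of subdivisions and the neighborhood, independently of $M$ and $r$, so that the tuple attached to any simplex is $O$-close. Let $\Phi$ be the subdivision map followed by
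$$(x_0,\dots,x_i)\longmapsto Pb_r(g_{x_0},\dots,g_{x_i}).$$
This is a random equivariant chain map of displacement at most $r+C$.

Put $u_s=\sum_\tau u(\tau)1_{B(\tau,s)}$, the sum being over the $j$-simplices of $\tilde T$. By Lemma \ref{l:carrier} there is a constant $s$ with $u[P(y_0,\dots,y_j)]\leq Cu_s(y_0)$. Let $y$ be a vertex of $b_r(1,h_1,\dots,h_j)$ and $t=d(o,y)$. For any ball $B\subset X$,
$$\int_{\{g\,:\,go\in B\}}u_s(gy)\,dg=\int_BA_tu_s\leq\int_BA_ru_{s'}$$
with a larger constant $s'$, because $|t-r|\leq C$. So \eqref{e:average} and Lemma \ref{l:sphere}(2) bound the expectation of $u[\Phi\sigma]$ by a constant times $e^{w_jr}\int_{B(\sigma,C)}A_ru_{s'}$. The chain $\Phi\sigma$ depends only on the variables $e_x$ with $x\in\sigma$. By Lemma \ref{l:LLL} there is a choice of $\Phi$ such that
\begin{equation}\label{e:push}
u[\Phi\sigma]\leq Ce^{w_jr}\int_{B(\sigma,C)}A_ru_{s'}\qquad\text{for every $j$-simplex }\sigma.
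\end{equation}

The right side is linear in $u$. Write $u=u'+u''$, where $u'$ is the restriction of $u$ to the set on which $u\leq ce^{-w_jr}$. For small $c$, the contribution of $u'$ to \eqref{e:push} is at most $1/2$. By Chebyshev's inequality and Cauchy--Schwarz, the number of $\sigma$ with $u[\Phi\sigma]\geq1$ is therefore at most
$$Ce^{2w_jr}\|A_ru''_{s'}\|_{L^2(M)}^2.$$
The support of $u''_{s'}$ in $M$ is covered by $Ce^{2w_jr}\|u\|_2^2$ unit balls. If this number is at most $\varepsilon(r)\vol(M)$, Theorem \ref{t:decay} bounds the last display by $Ce^{2(w_j-\mu)r}\|u\|_2^2$. Since $\mu>w_j$, we can choose $r$ so that this is at most $\theta\|u\|_2^2$, and then choose $\varepsilon_\theta$.
\end{proof}

\subsection{A Bochner estimate for small sets}

It remains to prove Theorem \ref{t:decay}. Let $Q=4n+2$ in the quaternionic case and $Q=22$ in the octonionic case. Write $\Delta=\dv\nabla$. For an open set $U\subset M$, let $\lambda_0(U)$ be the bottom of the Dirichlet spectrum of $-\Delta$.

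\begin{lemma}\label{l:FK}
There are $\mu\in(w_k,Q/2)$ and $R,\varepsilon>0$ such that $\lambda_0(U)>\Lambda:=\mu(Q-\mu)$ whenever $\vol B(U,R)\leq\varepsilon\vol(M)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:decay}]
Let $E$ be the given union of balls and $U=B(E,2r+2)$. If $\varepsilon(r)$ is small, Lemma \ref{l:FK} gives $\lambda_0(U)>\Lambda$. The Dirichlet problem $(-\Delta-\Lambda)v_0=\Lambda$ then has a non-negative solution. So $v=1+v_0$ is positive and satisfies $-\Delta v=\Lambda v$ in $U$. By the mean value property, $A_rv=\varphi(r)v$ on $E'=B(E,r+1)$, where $\varphi$ is the spherical function with eigenvalue $\Lambda$. Since $\mu<Q/2$, we have $\varphi(r)\leq Ce^{-\mu r}$; see \cite[Chapter IV]{He}. The function $A_rh$ is supported in $E'$, where $(A_rh)^2\leq A_r(h^2/v)\,A_rv$. As $A_r$ is self-adjoint,
$$\int(A_rh)^2\leq\varphi(r)\int_{E'}v\,A_r(h^2/v)=\varphi(r)\int_E\frac{h^2}v\,A_rv=\varphi(r)^2\int h^2.\qedhere$$
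\end{proof}

By Kostant's description of the spherical unitary dual \cite{Ko}, see also \cite{Co1}, the first non-zero eigenvalue of $M$ is at least $96$ in the octonionic case and at least $8n$ in the quaternionic case. In the octonionic case this gives $\lambda_0(U)\geq96(1-\vol(U)/\vol(M))$. Since $w_3(Q-w_3)=85$, Lemma \ref{l:FK} follows.

From now on $X=\mathbf H^n_{\mathbb H}$. Here $8n=2(Q-2)$, so the spectral gap alone does not suffice even for $k=2$. We improve on it by using the positivity of a ground state. The first of the two formulas below is a form of Corlette's Bochner formula \cite{Co2}. The second is non-linear.

Let $J_1,J_2,J_3$ be a local basis of the quaternionic structure. For a smooth function $\psi$, put $\xi=\nabla\psi$ and $S=\nabla\xi$, and let $S_h=\frac14(S-\sum_iJ_iSJ_i)$ be the $\mathbb H$-linear part of $S$. Define
\begin{align*}
V_1&=4S_h\xi-(\tr S)\xi,\\
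V_2&=|\xi|^{-2}\sum_i\bigl(\ip{SJ_i\xi}{\xi}J_i\xi-\ip{SJ_i\xi}{J_i\xi}\xi\bigr).
\end{align*}
These fields do not depend on the basis. The second is homogeneous of degree one in $\xi$, so it extends by zero to a Lipschitz field on $M$. Where $\xi\neq0$, put $\nu=\xi/|\xi|$ and write
$$S\nu=S_0\nu+\sum_ia_iJ_i\nu+b,\qquad SJ_i\nu=a_i\nu+\sum_lB_{il}J_l\nu+b_i,$$
with $b$ and $b_i$ orthogonal to the quaternionic line $\mathbb H\nu$. Put $\beta=\tr B$ and $b'=\sum_iJ_ib_i$.

\begin{lemma}\label{l:bochner}
Where $\xi\neq0$,
\begin{align*}
\dv V_1&\geq(S_0+\beta)^2+\frac{(\tr S-S_0-\beta)^2}{n-1}-(\tr S)^2+8(n-1)|\xi|^2+2|b-b'|^2,\\
\dv V_2&\geq\tfrac13\beta^2-\beta(S_0+\tr S)-12|\xi|^2-\tfrac{27}{40}|b-b'|^2.
\end{align*}
\end{lemma}

\begin{proof}
Choose the $J_i$ parallel at the point considered. We use the identity $(\nabla_YS)Y'-(\nabla_{Y'}S)Y=\mathsf R(Y,Y')\xi$. For an orthonormal basis $e_l$, the curvature tensor satisfies
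$$\mathrm{Ric}=-4(n+2),\qquad\sum_l\mathsf R(e_l,J_ie_l)=8nJ_i,\qquad\ip{\mathsf R(J_i\nu,\nu)\nu}{J_i\nu}=-4.$$
The first two of these give
\begin{align*}
\dv\bigl(S\xi-(\tr S)\xi\bigr)&=|S|^2-(\tr S)^2-4(n+2)|\xi|^2,\\
\dv\sum_iJ_iSJ_i\xi&=\sum_i\tr(J_iSJ_iS)-12n|\xi|^2.
\end{align*}
Subtracting, $\dv V_1=4|S_h|^2-(\tr S)^2+8(n-1)|\xi|^2$. The vector $\zeta=\sum_iJ_iSJ_i\nu$ equals $-\beta\nu+\sum_ia_iJ_i\nu+b'$, so
$$4S_h\nu=(S_0+\beta)\nu+b-b'.$$
Decompose $S_h$ into blocks along $\mathbb H\nu$ and its complement. By $\mathbb H$-linearity, the first diagonal block contributes $(S_0+\beta)^2$ to $4|S_h|^2$, and the off-diagonal blocks contribute $2|b-b'|^2$. The other diagonal block has size $4(n-1)$ and trace $\tr S-S_0-\beta$. This proves the first inequality.

In the divergence of $|\xi|^2V_2$, the terms containing $\nabla S$ add up to $\sum_i\ip{\mathsf R(J_i\xi,\xi)\xi}{J_i\xi}=-12|\xi|^4$. Using $\dv J_i\xi=\tr(J_iS)=0$ for the remaining terms, we get
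$$|\xi|^{-2}\dv(|\xi|^2V_2)=\sum_i|SJ_i\nu|^2+3\ip{\zeta}{S\nu}-\beta\tr S-12|\xi|^2.$$
Here $\ip\zeta{S\nu}=|a|^2-\beta S_0+\ip b{b'}$, while $|\xi|^{-2}\ip{\nabla|\xi|^2}{V_2}=2(|a|^2-\beta S_0)$. Therefore
$$\dv V_2=2|a|^2+|B|^2+\sum_i|b_i|^2+3\ip b{b'}-\beta(S_0+\tr S)-12|\xi|^2.$$
Finally $|B|^2\geq\beta^2/3$, $\sum_i|b_i|^2\geq|b'|^2/3$, and
$$\tfrac13|b'|^2+3\ip b{b'}=\tfrac{10}3|b'|^2+3\ip{b-b'}{b'}\geq-\tfrac{27}{40}|b-b'|^2.\qedhere$$
\end{proof}

These inequalities will be combined using the following coefficients.

\begin{lemma}\label{l:poly}
There are $\kappa\in(0,2]$, $\gamma>0$ and $q\in\R$ such that the polynomial
\begin{align*}
F(s,y)={}&y^2+\frac{(1+y)^2}{n-1}-1+\frac\kappa3(s-y)(4s-y-3)\\
&+\gamma\bigl(2-2s-(s-q)^2\bigr)
\end{align*}
and the number $\ell=8(n-1)-12\kappa\geq0$ satisfy
$$\inf_{\R^2}F+\frac{\ell}{k(Q-k)}>0.$$
\end{lemma}

\begin{proof}
Let $k=2$, so that $k(Q-k)=8n$. Take $\gamma=\kappa$ and $q=1$. Minimizing over $s$ gives
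$$F+\frac\ell{8n}\geq\frac n{n-1}\Bigl(y+\frac1n\Bigr)^2+\kappa\Bigl(\frac14-\frac32\Bigl(y+\frac1n\Bigr)-\frac74y^2\Bigr).$$
The coefficient of $\kappa$ is positive at $y=-1/n$. So for small $\kappa$ the right side has a positive lower bound.

Let $k=3$ and put $p=n-1\geq8$, so that $k(Q-k)=12p+9$. Take
$$\kappa=2,\qquad\gamma=\frac{5p+8}{5p+3},\qquad q=\frac{5p+6}{5p+8}.$$
Then $\ell=8(p-3)$, and expanding shows that
$$F=\frac{5p+3}{3p}\Bigl(y-\frac{5ps-3p-3}{5p+3}\Bigr)^2-\frac{15p^2-16p-60}{(5p+3)(5p+8)}.$$
After clearing denominators, the desired inequality reads
$$20p^3-103p^2-264p-36>0.$$
The left side equals $1500$ at $p=8$ and is increasing from there on.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:FK} in the quaternionic case]
By Lemma \ref{l:poly} we can choose $\mu$ slightly greater than $k=w_k$ so that $c_0=\inf F+\ell/\Lambda$ is positive. Suppose that $\lambda_0(U)\leq\Lambda$ and that $U'=B(U,R)$ has volume at most $\varepsilon\vol(M)$. We derive a contradiction for large $R$ and small $\varepsilon$. The constants below depend only on $n$.

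Choose a smooth function $\mathcal V:M\to[0,\Lambda+1]$ which vanishes on $U$, equals $\Lambda+1$ off $U'$, and satisfies $|\nabla\mathcal V|\leq C/R$. Let $\psi>0$ be the ground state of $-\Delta+\mathcal V$ on $M$, with $\int\psi^2=1$. Its eigenvalue $E$ lies in $[0,\Lambda]$. The function $\lambda=E-\mathcal V$ satisfies
$$\Delta\psi=-\lambda\psi,\qquad\lambda\leq\Lambda,\qquad|\nabla\lambda|\leq C/R,\qquad\lambda\leq-1\text{ off }U'.$$
The Harnack and Schauder inequalities, applied in $X$, give $|\xi|+|S|\leq C\psi$.

We first show that $\lambda$ is positive on a definite part of the mass of $\psi$. Since $\int\lambda\psi^2=\int|\xi|^2\geq0$, we have $\int_{U'}\psi^2\geq1/(\Lambda+1)$. The mean $\bar\psi$ of $\psi$ satisfies $\int_{U'}\bar\psi^2\leq\varepsilon$. So $\|\psi-\bar\psi\|_2\geq c$ when $\varepsilon$ is small, and the spectral gap gives $\int\lambda\psi^2\geq c$. Writing $\lambda_+=\max(\lambda,0)$, Jensen's inequality yields
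\begin{equation}\label{e:mass}
\int\lambda_+^3\psi^2\geq c_1>0.
\end{equation}

Put $V_3=\psi\xi$ and $V_4=|\xi|^2\xi/\psi$, and consider the Lipschitz field
$$V=V_1+\kappa V_2-\bigl(\ell+\gamma(3-2q)\lambda\bigr)V_3-\gamma V_4.$$
It satisfies $|V|\leq C\psi^2$. Almost everywhere on $\{\lambda>0\}$ we have $\xi\neq0$, since $S=0$ almost everywhere on $\{\xi=0\}$ while $\tr S=-\lambda\psi$. At such points define $e,s,y$ by
$$|\xi|^2=\lambda\psi^2e,\qquad S_0=\lambda\psi s,\qquad S_0+\beta=\lambda\psi y.$$
As $\frac{27}{40}\kappa\leq2$, Lemma \ref{l:bochner} gives
$$\frac{\dv(V_1+\kappa V_2)}{\lambda^2\psi^2}\geq y^2+\frac{(1+y)^2}{n-1}-1+\frac\kappa3(s-y)(4s-y-3)+\frac{\ell e}\lambda.$$
Direct computation gives $\dv V_3=\lambda\psi^2(e-1)$ and $\dv V_4=\lambda^2\psi^2(2es-e-e^2)$. Moreover
\begin{align*}
e^2+e-2es-(3-2q)(e-1)&=(e-s-1+q)^2+2-2s-(s-q)^2\\
&\geq2-2s-(s-q)^2.
\end{align*}
Adding these, almost everywhere on $\{\lambda>0\}$ we obtain
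$$\dv V\geq\lambda^2\psi^2\Bigl(F(s,y)+\frac\ell\lambda\Bigr)-C|\nabla\lambda|\psi^2\geq c_0\lambda^2\psi^2-\frac CR\psi^2.$$
The divergence theorem and \eqref{e:mass} now give
$$0=\int_M\dv(\lambda_+V)\geq c_0\int\lambda_+^3\psi^2-\frac CR\geq c_0c_1-\frac CR,$$
which is false for large $R$.
\end{proof}

\begin{thebibliography}{DKW}

\bibitem[At]{At} O. Attie, Quasi-isometry classification of some manifolds of bounded geometry, {\em Math. Z.} 216 (1994).

\bibitem[BS1]{BS1} U. Bader and R. Sauer, Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group, {\em Geom. Funct. Anal.} 36 (2026), 981--997.

\bibitem[BS2]{BS2} U. Bader and R. Sauer, Higher property T and below-rank phenomena of lattices, arXiv:2511.20192.

\bibitem[Be]{Be} N. Bergeron, Premier nombre de Betti et spectre du laplacien de certaines vari\'et\'es hyperboliques, {\em Enseign. Math.} 46 (2000).

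\bibitem[BW]{BW} A. Borel and N. Wallach, {\em Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Co1]{Co1} K. Corlette, Hausdorff dimensions of limit sets I, {\em Invent. Math.} 102 (1990).

\bibitem[Co2]{Co2} K. Corlette, Archimedean superrigidity and hyperbolic geometry, {\em Ann. of Math.} 135 (1992).

\bibitem[Do]{Do} J. Dodziuk, Sobolev spaces of differential forms and de Rham--Hodge isomorphism, {\em J. Differential Geom.} 16 (1981).

\bibitem[DKW]{DKW} D. Dotterrer, T. Kaufman and U. Wagner, On expansion and topological overlap, arXiv:1506.04558.

\bibitem[Ep]{Ep} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, {\em Word processing in groups}, Jones and Bartlett, 1992.

\bibitem[EL]{EL} P. Erd\H{o}s and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in {\em Infinite and finite sets}, North-Holland, 1975.

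\bibitem[EK]{EK} S. Evra and T. Kaufman, Bounded degree cosystolic expanders of every dimension, arXiv:1510.00839.

\bibitem[FL1]{FL1} M. Fr\c{a}czyk and B. Lowe, Minimal submanifolds and waists of locally symmetric spaces, arXiv:2412.01510.

\bibitem[FL2]{FL2} M. Fr\c{a}czyk and B. Lowe, Minimal submanifolds and waists of locally symmetric spaces, arXiv:2609.40200 (partially superseding \cite{FL1}).

\bibitem[Gr1]{Gr1} M. Gromov, Filling Riemannian manifolds, {\em J. Differential Geom.} 18 (1983).

\bibitem[Gr2]{Gr2} M. Gromov, Singularities, expanders and topology of maps, Part 2, {\em Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem[Gru]{Gru} M. Gruber, Filling invariants of stratified nilpotent Lie groups, arXiv:1507.04871.

\bibitem[He]{He} S. Helgason, {\em Groups and geometric analysis}, Academic Press, 1984.

\bibitem[KKL]{KKL} T. Kaufman, D. Kazhdan and A. Lubotzky, Ramanujan complexes and bounded degree topological expanders, arXiv:1408.6351.

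\bibitem[Ko]{Ko} B. Kostant, On the existence and irreducibility of certain series of representations, {\em Bull. Amer. Math. Soc.} 75 (1969).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, Unitary representations with non-zero cohomology, {\em Compositio Math.} 53 (1984).

\bibitem[Yo]{Yo} R. Young, Filling inequalities for nilpotent groups through approximations, {\em Groups Geom. Dyn.} 7 (2013).

\end{thebibliography}

\end{document}
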